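# Normal diffusion rate on wind-tree models with many obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the billiard in the plane with $N$ parallel rectangular obstacles in each cell of $\mathbb Z^2$. We show that the diffusion rate of a generic table tends to $1/2$, the rate of Brownian motion, as $N\to\infty$. This confirms a numerical prediction of C. Fougeron. Equivalently, the top Lyapunov exponent of the Hodge bundle over the principal stratum of quadratic differentials tends to $1/2$ in large genus.

## 1. Introduction

P. and T. Ehrenfest [EE] proposed the wind-tree model, a point particle bouncing among parallel rectangles, as a mechanical model of a diffusing gas. Its periodic version, with one rectangle in each cell of $\mathbb Z^2$, goes back to J. Hardy and J. Weber [HW].

Teichmüller dynamics has shown that the periodic model is far from diffusive. V. Delecroix, P. Hubert and S. Lelièvre [DHL] proved that its *diffusion rate*
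$$\limsup_{t\to\infty}\frac{\log d(x,\phi^\theta_t(x))}{\log t}$$
is $2/3$ in almost every direction $\theta$. V. Delecroix and A. Zorich [DZ] computed the rate for one generic symmetric right-angled obstacle, and found that it tends to $0$ as the number of corners grows. A. Pardo [Pa] counted the closed trajectories on these tables and proved that the rate is always positive.

It is natural to ask whether the exponent $1/2$ of ordinary diffusion comes back when the cell contains many obstacles. Let $\mathcal B_N$ be the family of $\mathbb Z^2$-periodic tables with $N\ge2$ disjoint axis-parallel rectangles per cell, with Lebesgue measure on their sizes and positions. C. Fougeron [Fo] proved that almost all tables in $\mathcal B_N$ share one diffusion rate $\delta_N$, in almost every direction. His experiments indicated that $\delta_N\to1/2$. We prove this.

**Theorem 1.1.** *The diffusion rate $\delta_N$ of almost every wind-tree billiard in $\mathcal B_N$ satisfies*
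$$\lim_{N\to\infty}\delta_N=\frac12 .$$

Let $\lambda_1^+(g)\ge\dots\ge\lambda_g^+(g)$ be the non-negative Lyapunov exponents of the Hodge bundle over the principal stratum $\mathcal Q(1^{4g-4})$ of quadratic differentials. The main theorem of [Fo] says that $\delta_N=\lambda^+_1(N+1)$. Thus Theorem 1.1 is equivalent to the following.

**Theorem 1.2.** $\displaystyle\lim_{g\to\infty}\lambda_1^+(g)=\frac12$.

The exact rates in [DHL, DZ] come from bundles of rank two, where it is enough to know the sum of the exponents. Here the rank grows with $N$. The sum formula of A. Eskin, M. Kontsevich and A. Zorich [EKZ] only gives $\liminf\delta_N\ge5/18$.

Volumes and Siegel–Veech constants of the principal stratum are understood in large genus, by work of A. Aggarwal [Ag] and of V. Delecroix, É. Goujard, P. Zograf and A. Zorich [DGZZ]. Limits of individual exponents were found for hyperelliptic components by A. Eskin, M. Kontsevich, M. Möller and A. Zorich [EKMZ]. For the other components of strata of Abelian differentials, Kontsevich and Zorich predicted the limit $1/2$ for the second exponent (see [Zo]). We do not treat those strata, nor the obstacles with concave corners also considered in [Fo].

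### 1.1. Strategy of the proof

A horizontal segment $I$ cuts a random surface into bands. The Oseledets vectors depend only on the horizontal foliation, that is, on the heights of the bands and on their gluing. Given these data, the widths are essentially independent exponential variables, a familiar fact from Rauzy–Veech theory [Ve, AGY].

Changing many widths slightly has little effect on their law, but it displaces a trajectory by a large amount when it crosses $I$. The vertical flow is therefore statistically close to a noisy flow. The noisy flow mixes quickly, for the same reason as the chains with deterministic jumps of S. Chatterjee and P. Diaconis [CD].

For the upper bound, we apply this to the finitely additive measure that A. Bufetov [Bu] attaches to the top Oseledets vector. For the lower bound we follow a subspace of large dimension instead of one vector. We show that its delocalized directions grow at rate $1/2$ and stay delocalized, and that a definite part of the other directions becomes delocalized at each step.

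Both bounds need a description of the Masur–Veech measure in large genus. We write it as a model of Euclidean triangles glued along a random trivalent graph, and analyze it with Hankel operators and a Peierls argument.

### 1.2. Side results

The proof shows that many exponents accumulate at $1/2$.

**Theorem 1.3.** *There is $\kappa>0$ such that $\lambda_i^+(g)\to1/2$ as $g\to\infty$, uniformly for $i\le g^{1-\kappa}$.*

### 1.3. Structure of the paper

In §2 we introduce coordinates. In §3 we state the properties of a random surface that we use. In §4 we compare true and noisy orbits. The upper bound is proved in §5 and the lower bound in §6. The combinatorial estimates behind §3 are in the appendix.

## 2. Background

### 2.1. The Hodge bundle

We give $\mathcal Q(1^{4g-4})$, with no condition on the area, the probability measure proportional to $\operatorname{Area}\cdot e^{-\operatorname{Area}}dX$. After rescaling to area one, this is the Masur–Veech measure. It is invariant under the Teichmüller flow $g_t$, which divides vertical lengths by $e^t$.

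For $v\in H^1(X,\mathbb R)$, let $\|v\|_X$ be the infimum of the sup norms of closed forms representing $v$. Under $g_t$ it changes by a factor at most $e^{|t|}$. The exponents $\pm\lambda_i^+$ of this cocycle are simple [BDGGS]. The span of the first $k$ Oseledets lines is defined by backward decay, and depends only on the horizontal measured foliation.

### 2.2. Charts

Put $n=6g-3$. A *random chart* consists of a random $X$ and a horizontal segment $I$ of length $\ell$, issued from a uniformly random point in a random sense. The two endpoints of $I$ are the *tips*.

**Bands and ends.** Draw the vertical rays from the zeros and the tips until they meet $I$. They cut $X\setminus I$ into $n$ rectangles, the *bands* (compare [BL]). The boundary of $X\setminus I$ is a circle $\mathbb S$ of length $2\ell$, made of the two *sides* of $I$. It is tiled by the $2n$ horizontal sides of the bands, which we call *ends*. A *run* is a set of consecutive ends.

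For an end $a$, we write $\bar a$ for the other end of its band. The height, width and area of that band are $h_a$, $w_a$ and $A_a=w_ah_a$.

Let $\jmath:\mathbb S\to\mathbb S$ cross the bands vertically, and let $\iota$ exchange the two sides of $I$. The return map of the vertical flow, in both senses, is the piecewise rotation $T=\iota\jmath$. The involution $\iota$ conjugates $T$ to $T^{-1}$.

A class $v$ defines a function on $\mathbb S$. Its value $v(a)$ on the end $a$ is the period of the loop that crosses the band from $a$ and closes along $I$. Note that $v(\bar a)=-v(a)$.

**The graph.** The $V=2n/3$ zeros and tips are the vertices of a trivalent ribbon graph $\Gamma$. Its edges are the bands, and its only face is $\mathbb S$. If the rays from a zero have lengths $y_1,y_2,y_3$, the three adjacent bands have heights $y_i+y_j$. So the heights satisfy the triangle inequalities at each vertex. The same holds at a tip, with one $y_i$ equal to zero.

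Put $\sigma_a=\pm1$ if both ends of the band are on the first, respectively the second, side of $I$, and $\sigma_a=0$ otherwise. Then $\sum\sigma w=0$.

The heights are normal coordinates for the horizontal foliation, and the widths are arc weights for the vertical one. In both, Thurston measure is Lebesgue measure. Hence charts, modulo the action $(h,w)\mapsto(h/t,tw)$ of the flow, have law proportional to
$$\ell^{-1}\,\boldsymbol\delta(y)\,\boldsymbol\delta(y')\,\boldsymbol\delta\Big(\sum\sigma w\Big)\prod_{\text{bands}}e^{-A}\,dA\,\frac{dh}h,\qquad \ell=\sum_{\text{bands}}w .\tag{2.1}$$
Here $y,y'$ are the two vanishing lengths and $\boldsymbol\delta$ is the Dirac mass. We omit a bounded lattice factor, which plays no role. The law does not depend on the chosen length of $I$.

**The past.** The *past* of a chart consists of $\Gamma$, the two corners at the tips, and the heights up to scale. Unless stated otherwise, we fix the scale by
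$$\mu(h):=\sum_{\text{bands}}(\tanh\log h-c_0)=0,\qquad c_0=\int_0^\infty(\tanh\log h)\,he^{-h}dh .$$
Given the past, let $\mathbb P_0$ be the law of the widths obtained by dropping $\ell^{-1}$ from (2.1). It is log-concave. Put $\bar w_a=\mathbb E_0w_a$.

For a log-concave law, a non-negative linear functional has exponential tails at the scale of its mean. It is smaller than $t$ times its mean with probability $O(t)$.

### 2.3. Conventions

We fix a small $\varepsilon>0$ and let $n\to\infty$. Constants $c,C$ may depend on $\varepsilon$. We write $A\lesssim B$ for $A\le n^{O(\varepsilon)}B$, where the constant in $O(\varepsilon)$ is absolute. Put
$$m=n^{0.48},\qquad M=n^{0.992},\qquad \delta=n^{-0.0009}.$$
An end is called:

- *tall* if $h>n^\varepsilon$;
- *narrow* if $h\ge n^{-0.001}$;
- *exceptional* if $h\le n^{-0.47}$, and *ordinary* otherwise;
- *inner* if at least $n^{0.993}$ ends separate it from the tips.

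## 3. Typical charts

**Proposition 3.1.** *There are an absolute constant $q$ and a set of pasts of probability at least $1-n^{-0.01}$, called typical, with the following properties. Those that involve the widths hold with probability at least $1-n^{-10}$, both under $\mathbb P_0$ and under the true conditional law.*

1. *All heights and all non-zero ray lengths lie in $[n^{-C},n^C]$. At most $C$ ends are tall. For each fixed $p$, $\Gamma$ has $n^{o(1)}$ cycles of length at most $p$. A run of $k$ ends contains $\lesssim k\eta^2+1$ ends with $h\le\eta$.*
2. *At most $q$ pairs of exceptional ends are separated by fewer than $n^{0.49}$ ends.*
3. *We have $n\lesssim\ell\lesssim n$ and $A_a\lesssim1$. A run of $k\ge n^\varepsilon$ ends has width $\gtrsim k$. The exceptional ends have total width $\lesssim n^{0.95}$.*
4. *Two runs of $k\le n^{1/2}$ and $k'$ ends are joined by $\lesssim kk'/n+1$ bands.*
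5. *Let $S,S'$ be disjoint unions of runs of at least $n^{0.4}$ ends, with $|S|,|S'|\ge n^{0.9}$. The non-tall bands joining $S$ to $S'$ have number and total width $\gtrsim|S||S'|/n$.*
6. *Let $y,y'\in\mathbb S$ and let $\theta$ be uniform in $[-m,m]$. Consider the event that $y+\theta$ and $y'+\theta$ lie in different narrow ends, and that their images under $T$ are within $4M$ of each other in $I$. It has probability $\lesssim n^{-0.005}$.*
7. *After an independent uniform variable in $[0,1]$ is added to one suitable area, the areas have density at most $n^C$ with respect to independent standard exponential variables.*

We call these properties (T1)–(T7). They are proved in the appendix. By (T3), $\mathbb P_0$ and the true conditional law have densities $\lesssim1$ with respect to each other on typical widths. We discard atypical widths without comment.

Define the quadratic form
$$\mathsf N(v)=\sum_av(a)^2/h_a .$$
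In a typical chart,
$$n^{-C}\mathsf N(v)\le\|v\|_X^2\le n^C\mathsf N(v).\tag{3.1}$$
The first inequality follows from the definition of $v(a)$. For the second, represent $v$ by a form that vanishes on $I$, is constant along each ray, and is interpolated linearly across the bands.

The upper bound needs one more property.

**Lemma 3.2.** *With probability $1-o(1)$, all heights are at most $n^{2\varepsilon}$.*

*Proof.* Suppose that the chart is typical, with at most $p$ tall bands and with largest height $t>n^{2\varepsilon}$. By the pigeonhole principle there is $i\le p$ with the following property, where $\rho=n^{\varepsilon(3p)^{i-1-p}}$. The set $U$ of the $i$ highest bands has heights at least $t/\rho$, and all other heights are at most $t\rho^{-3p}$.

By the triangle inequalities, every vertex meeting $U$ meets it at least twice. So each component of $U$ contains a cycle, and (T1) leaves $n^{o(1)}$ possible sets $U$.

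Fix $U$ and the other heights, and let $x$ be the larger of $1$ and their maximum. The heights in $U$ range over a polyhedron $Q+\mathcal C$. Here $Q$ lies in a ball of radius $Cx$, and $\mathcal C$ is one of boundedly many cones. This cone contains a positive vector. Some vertex meets $U$ exactly twice, so $d=\dim\mathcal C<|U|$.

Let $\omega$ be the volume of the projection of the polyhedron along the span of $\mathcal C$. The part where all coordinates are comparable to $x$ has $\prod dh/h$-measure at least $c\,\omega x^{d-|U|}$. The part where they lie in $[t/\rho,2t]$ has measure at most $C\omega\rho^pt^{d-|U|}$.

Passing from the second part to the first, with the areas fixed, changes $\sum\sigma w$ by $\lesssim1$. We compensate by rescaling $\gtrsim n^{0.98}$ bands with $\sigma=1$, which exist by (T5). By computation (4.1) below, this costs a factor $1+o(1)$. Summing over dyadic $t\ge x\rho^{3p}$, each $U$ has probability $O(\rho^{-2p})$. ∎

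## 4. True orbits and shifted orbits

In this section the past is fixed and typical, and $R\le n^{0.00001}$.

### 4.1. Shifting the landings

A *shifted orbit* is a sequence $x_j=Tx_{j-1}+\theta_j$ in $\mathbb S$, with $|\theta_j|\le m$. Its *itinerary* is the sequence of ends $a_j\ni x_j$. Its *offsets* are the positions of the $x_j$ inside the $a_j$. Its $j$-th *landing* is $Tx_{j-1}$. This landing involves the ends $\bar a_{j-1}$ and $a_j$, one on each side of $I$. Distances between landings are measured in $I$.

Divide each side into *blocks*, which are runs of about $n^{0.99}$ ends. Their widths are $n^{0.99\pm O(\varepsilon)}$. Choose a side. One or two itineraries of length $O(R)$, with given shifts, are *admissible* if:

- two landings have the same shift whenever their blocks on that side are at most two apart;
- landings in the first or last block have shift zero.

For example, it is enough that the shifted landings involve inner ends, and that landings within distance $M$ have equal shifts.

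**Lemma 4.1.** *For admissible data there is an injective map $w\mapsto w'$ on typical widths that changes $\mathbb P_0$ by a factor $1+O(n^{-0.009})$. It turns the shifted orbits with these itineraries into true orbits with the same offsets. It preserves $\ell$ and the widths of the bands used. It moves the ends involved in landings by at most $m$. It does not move those on the other side, nor those of landings with shift zero.*

*Proof.* Group the visited blocks of the chosen side into clusters, joining blocks that are at most two apart. On the other side, choose a block $B^*$ containing no end of a band used by the itineraries.

Consider a cluster with shift $\theta\neq0$. Rescale the non-tall bands joining the preceding block to $B^*$, so that their total width changes by $-\theta$. Do the same for the following block, with $+\theta$. This preserves the length of each side and of $B^*$. It moves the cluster by $-\theta$ and moves no other end involved in a landing. Since $\iota$ reverses orientation, each landing in the cluster is displaced by $+\theta$ relative to its next end, in whichever sense it crosses $I$.

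Suppose that a rescaled group has $k$ bands, total width $W$ and total area $A$. By (T5) and (T7), we have $k\gtrsim n^{0.98}$, $W\gtrsim k$ and $|A-k|\lesssim\sqrt k$. With $\eta=\pm\theta/W$, the measure is multiplied by
$$(1+\eta)^{k-1}e^{-\eta A}=1+O\big(n^{O(\varepsilon)}m/\sqrt k\big).\tag{4.1}$$
There are $O(R)$ groups. ∎

We use the lemma in two ways.

**Coupling.** Fix the initial ends, and draw the widths and initial points from $\mathbb P_0\otimes\mathrm{Leb}$, normalized. Draw the shifts, and stop the orbits, by rules depending only on the itineraries. Suppose that the result is admissible with probability $1-O(\delta)$. Summing Lemma 4.1 over itineraries, we can couple shifted and true orbits as follows. Outside probability $O(\delta)$, they have the same itineraries, offsets and widths of visited bands, and their landings differ by $O(m)$.

**The last landing.** Suppose that the last landing $T^sx$ involves an inner end and is farther than $M$ from all other landings. Apply Lemma 4.1 on the side of $a_s$, shifting only this landing. Let $\varphi$ be a function of the end, determined by the past. In any expected integral over such orbits, we may then replace $\varphi(a_s)$ by
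$$\varphi^\sharp(T^sx),\qquad \varphi^\sharp(y)=\frac1{2m}\int_{-m}^m\varphi(y+\theta)\,d\theta .\tag{4.2}$$
The other factors may depend on the other ends and on the landings. The error is at most $\delta$ times the integral with absolute values.

### 4.2. Mixing of shifted orbits

From now on, shifts are uniform in $[-m,m]$. By (T1), (T3) and (T4), for every $y\in\mathbb S$ and every arc $J$,
$$\begin{aligned}&\mathbb P_\theta(y+\theta\text{ is ordinary and not narrow})\lesssim n^{-0.001},\\&\mathbb P_\theta\big(y+\theta\text{ is narrow},\ T(y+\theta)\in J\big)\lesssim n^{0.001}\Big(\frac1m+\frac{|J|}n\Big).\end{aligned}\tag{4.3}$$

Call $y$ *clear* if it is farther than $m$ from the exceptional ends. There are $\lesssim n^{0.06}$ such ends, of total width $\lesssim n^{0.95}$. Hence, outside probability $\lesssim n^{-0.001}$, a clear landing leads to a narrow end. With the same probability, the next landing is clear, involves inner ends, and is farther than $4M$ from any $O(R)$ given points.

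**Lemma 4.2.** *There is $s_0\lesssim1$ with the following property. Fix typical widths, start from a clear landing, and use independent shifts. Then the law of $x_{s_0}$ is within $n^{-0.001+O(\varepsilon)}$ of the uniform law on $\mathbb S$, in total variation.*

*Proof.* Divide $\mathbb S$ into runs of about $n^{0.4}$ ends, and start from the clear landing $y$. By (4.3), at least half of the law of the next landing is carried by clear points and gives mass $\lesssim n^{0.001}/m$ to each arc of length $2m$.

The arc of radius $m$ around a clear point contains $\gtrsim m$ ends, by (T1). So the density of $x_2$ is bounded below by a function $\varphi_y$, constant on our runs, with
$$\varphi_y\lesssim n^{-0.959},\qquad \sum_a\varphi_y(a)\gtrsim1 .$$

If $\iota x'$ is clear, time reversal shows that the density of $x_4$ at $x'$ is at least $\sum_aw_a\varphi_y(a)\varphi_{\iota x'}(\bar a)$. Decompose both functions into level sets. Those with fewer than $n^{0.92}$ ends carry negligible mass. To the others apply (T5), after passing to disjoint subsets of comparable size. The density is therefore $\gtrsim1/n$.

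Thus two orbits at clear landings can be made to coincide in four steps with probability $\gtrsim1$. Repeat this $n^{O(\varepsilon)}$ times, taking for the second orbit a uniformly distributed one. ∎

**Proposition 4.3.** *There is $s_1\lesssim1$ with the following property. Let $0\le f\lesssim1$ be a function of the end, determined by the past, with $\int f\lesssim k$. Outside a set of points $x$ of expected measure $\lesssim\delta n$, the orbit $(T^jx)_{|j|\le R}$ uses only narrow inner ends, and its landings are more than $M$ apart. Moreover, along every stretch of $s\ge s_1$ steps of this orbit:*

1. *the heights have sum $\gtrsim s$;*
2. *the points with the same itinerary form an interval of length $\lesssim1/s$;*
3. *the values of $f$ have sum $\lesssim sk/n+1$.*

*Also, $\mathbb E_0\int f\cdot f\circ T^s\lesssim k^2/n+\delta n$ for $s_1\le s\le R$.*

*Proof.* Couple the orbit with one that has independent shifts. By Lemma 4.2, the latter, sampled every $s_0$ steps, is $O(\delta)$-close to a sequence of independent uniform points.

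A uniform point has $h\gtrsim1$ with probability $\gtrsim1$. For $u\le1$, it is within $u$ of the left endpoint of its end with probability $\gtrsim u$, and likewise for the right endpoint. All the claims follow, using Chernoff's bound. ∎

Call $x$ *$s$-regular* if $a_1,\dots,a_{s-1}$ are narrow and $\bar a_0,\dots,\bar a_{s-1}$ are inner. Two orbits of lengths $s$ and $s'$ are *parallel* if $s=s'$ and $a_j=a'_j$ for $0<j<s$.

**Proposition 4.4.** *Let $a,a'$ be any two ends and let $1\le s'\le s\le R$. Consider the pairs $(x,x')\in a\times a'$ such that:*

- *$x$ is $s$-regular and $x'$ is $s'$-regular;*
- *the two orbits are not parallel;*
- *$T^sx$ is within $M$ of another landing of either orbit.*

*Their expected measure is $\lesssim\delta\bar w_a\bar w_{a'}$.*

*Proof.* Use independent shifts $\theta_j$, the same for both orbits. Stop an orbit when it enters an end that is not narrow. By (4.3), outside probability $O(\delta)$, all later landings are inner, and landings with different indices are more than $3M$ apart. By (T6), the same is true of the two landings of index $j+1$, unless $a_j=a'_j$.

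The itineraries are then admissible. Moreover, $a_j=a'_j$ forces $a_i=a'_i$ for $1\le i\le j$. The coupling transfers this to the true orbits. ∎

## 5. The upper bound

**Theorem 5.1.** $\limsup_{g\to\infty}\lambda_1^+(g)\le1/2$.

The Oseledets vector might be concentrated anywhere on the surface. So we need decay of correlations from every starting end, including those that lead into exceptional ends.

### 5.1. Passing through exceptional ends

The *forward excursion* of $x$ consists of its landings up to the first one that enters an ordinary end. The backward excursion is defined by time reversal. An excursion is *tame* if it has at most $R$ landings, each arriving from an inner end.

Let $T_*$ be the first return map of $T$ to the ordinary ends. Let $v$ be a class determined by the past, and put $\bar{\mathsf N}=\sum_a\bar w_av(a)^2$. Define $F=v$ at ordinary points whose two excursions are tame, and $F=0$ elsewhere.

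**Proposition 5.2.** *There is an absolute $\gamma>0$ such that the following hold for $R=n^\gamma$.*

1. $\big|\mathbb E_0\int F\cdot F\circ T_*^s\big|\lesssim\sqrt\delta\,\bar{\mathsf N}$ *for $s_0+2\le s\le R$.*
2. *Let $a$ be any end. Consider the points of $a$ whose forward excursion is tame, and is followed within $R$ steps by an exceptional end. Their expected measure is $\lesssim\delta\bar w_a$.*

*Proof.* Fix typical widths and a first landing $y$. Use one shift $\theta$ throughout the first $R$ landings of the excursion. We claim that there is a set $Z$ of $R^{O(q)}$ points, independent of $\theta$, such that $x_j\in Z+j\theta$.

Put $r=100Rm$. A *gap* is an arc of length at most $r$, possibly a point, between two consecutive exceptional ends. By (T2) and (T3) there are at most $q$ gaps. Cover the exceptional part of the $2r$-neighborhoods of the gaps and of $y$ by $O(q)$ intervals of length at most $Rm$, each inside one end.

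Take two shifted orbits starting in one such interval, possibly with different values of $\theta$. They stay within $3Rm$ of each other while they use the same ends. So they can enter different exceptional ends only within $3Rm$ of a gap.

Consider the first positive time at which some orbit from this interval is within $r$ of a gap. Until then, all orbits still in their excursion have the same itinerary. At that time they all lie in intervals of our family. Hence every excursion is a concatenation of words from a list of $O(q)$, followed by a prefix of one of them. The translation $x_j-j\theta-y$ depends only on the multiplicities of these words and on the prefix. This proves the claim.

The first ordinary point of a tame excursion therefore lies in one of $R^{O(q)}$ arcs of length $2Rm$, with density at most $R^{O(q)}/m$. So (4.3) applies to it, with a loss of $R^{O(q)}$. Use independent shifts afterwards. If $\gamma$ is small, then outside probability $O(\delta)$ the next $R+2$ landings are clear and inner. They are also more than $M$ away from each other and from the landings of the excursion.

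We can include the backward excursion, with the same $\theta$, and stop either excursion as soon as it fails to be tame. The resulting itineraries are admissible, and the coupling proves (2).

For (1), let $\omega(a,b)$ be the expected measure of the points $x\in a$ with $T_*^sx\in b$, such that both points have tame excursions. The uniform law gives the same mass to $b$ and $\bar b$. So Lemma 4.2 and the coupling give
$$\sum_b|\omega(a,b)-\omega(a,\bar b)|\lesssim\delta\bar w_a .$$
Invariance of Lebesgue measure gives $\sum_a\omega(a,b)\le\bar w_b$. Since $v(\bar b)=-v(b)$, the correlation equals
$$\frac12\sum_{a,b}v(a)v(b)\big(\omega(a,b)-\omega(a,\bar b)\big).$$
The Cauchy–Schwarz inequality finishes the proof. ∎

### 5.2. Proof of Theorem 5.1

We may assume that $\lambda=\lambda_1^+>1/2$. Let $v$ span the top Oseledets line.

We recall Bufetov's construction [Bu]. Let $\alpha_t$ be a closed form representing $v$ whose sup norm on $g_{-t}X$ is $e^{-\lambda t+o(t)}$. The diameter of $g_{-t}X$ grows subexponentially, so $\alpha_{t+1}-\alpha_t$ has a primitive of size $e^{-\lambda t+o(t)}$. Hence $\Phi(c)=\lim\int_c\alpha_t$ exists for every path $c$.

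The functional $\Phi$ is additive, has the periods of $v$, and vanishes on horizontal segments. On vertical segments of length $L\to0$ it is at most $L^{\lambda-o(1)}$. Its value across a band is $v(a)$.

Let $\Phi_L(z)$ be its value on the vertical segment of length $L$ issued from $z$, where $z$ is a point together with a vertical sense. Put
$$B_k=\sum_{j\le k}2^{-j/2}\|\Phi_{2^j}\|_2 .$$
This sum converges because $\lambda>1/2$. Since $\|\Phi_{2L}\|_2\le2\|\Phi_L\|_2$, we have $B_k\le B_{k+1}\le3B_k$. Also $B_k(X)=2^{-k/2}B_0(g_{k\log2}X)$. The ergodic theorem and recurrence give
$$\mathbb E\log(B_k/B_0)=(\lambda-\tfrac12)\,k\log2.\tag{5.1}$$

We use the Rademacher–Menshov decomposition: an interval is a union of dyadic intervals, at most two of each length. For $L\ge2^k$ it gives
$$\Big\|\sup\sum_i\Phi(c_i)^2\Big\|_1\le CLB_k^2.\tag{5.2}$$
The supremum is over families of disjoint subsegments $c_i$, of length at most $2^k$, of the segment of length $L$ issued from $z$.

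Now choose $I$, with $\ell=n$, and measure lengths on $X$ itself. By (T3), this differs from our normalization by a factor $n^{O(\varepsilon)}$. With probability $1-o(1)$, the chart is typical and all heights are at most some fixed $H\lesssim1$.

Normalize $v$ so that it is determined by the past. Applying (5.2) to the crossings of the bands gives $\sum w_av(a)^2\lesssim B_0^2$. By log-concavity, $\bar{\mathsf N}\lesssim B_0^2$ with probability $1-o(1)$.

Let $1\le L\le\sqrt R$ be a power of two. Extend the segment issued from $z$ by $3H$ on both sides. Call $z$ *bad* if this longer segment meets $I$ more than $n^\varepsilon(L+6H)$ times, or meets it within $n^{0.994}$ of a tip.

For fixed $X$ and $z$, this has probability $O(n^{-\varepsilon})$ over the choice of $I$, by Markov's inequality. Up to a scalar, $\Phi$ does not depend on $I$. So with probability $1-o(1)$, for every such $L$, the bad points carry at most half of $\|\Phi_L\|_2^2$.

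For the other points, all excursions met are tame. We split $\Phi_L(z)$ into three parts.

*The two incomplete bands.* By (5.2), their contribution has squared norm $\lesssim LB_0^2$.

*The ordinary bands.* They contribute a Birkhoff sum of $F$ under $T_*$, of length $\lesssim L$. Its initial point has density $\lesssim1$ with respect to Lebesgue measure on $\mathbb S$. By Proposition 5.2(1), sums of fixed length $l\le R$ have expected squared norm $\lesssim l\bar{\mathsf N}$. The dyadic decomposition bounds the maximum over $l$, with a logarithmic loss. The expected squared norm is therefore $\lesssim L\bar{\mathsf N}$.

*The exceptional bands.* If they are consecutive, they form a segment of length at most one, and (5.2) applies. Otherwise, each of them is in the situation of Proposition 5.2(2), forwards or backwards. By the Cauchy–Schwarz inequality, this case has expected squared norm $\lesssim RL\delta\bar{\mathsf N}$.

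Thus $\|\Phi_L\|_2^2\lesssim LB_0^2$ for all these $L$, with probability $1-o(1)$. Taking $2^k$ of order $\sqrt R$ in (5.1), we get
$$(\lambda-\tfrac12)\,\tfrac\gamma2\log n\le(O(\varepsilon)+o(1))\log n .$$
As $\gamma$ is absolute and $\varepsilon$ is arbitrary, the theorem follows. ∎

## 6. The lower bound

In this section
$$R=n^{10^{-5}},\qquad\Lambda=\sqrt R,\qquad\kappa=10^{-7},\qquad k=\lfloor n^{1-\kappa}\rfloor,$$
and $\varepsilon$ is much smaller than $\kappa$.

**Theorem 6.1.** $\displaystyle\liminf_{g\to\infty}\frac1k\sum_{i\le k}\lambda_i^+(g)\ge\frac12$.

Since $k\ge2g^{1-\kappa}$, Theorems 5.1 and 6.1 imply Theorems 1.2 and 1.3, and hence Theorem 1.1.

### 6.1. Diffuse subspaces

Let $E$ be the span of the first $k$ Oseledets lines. For $G\subset E$, take an $\mathsf N$-orthonormal basis $(e_i)$ and put
$$p_G(a,a')=\sum_ie_i(a)e_i(a'),\qquad b(G)=\sum_{\text{blocks }B}\ \sum_{a,a'\in B}\frac{p_G(a,a')^2}{h_ah_{a'}} .$$
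The same sum over all pairs of ends equals $\dim G$.

The term of a block $B$ is the squared Hilbert–Schmidt norm, on $(G,\mathsf N)$, of the form $\sum_{a\in B}v(a)^2/h_a$. In particular, $b$ decreases when we pass to a subspace. The sum over $B\times B'$ is at most the average of the terms of $B$ and $B'$.

Call $G$ *diffuse* if $b(G)\le kn^{-\kappa/2}$. Let $\Delta$ be the least codimension of a diffuse subspace of $E$, and put $\Delta=k$ for atypical pasts. Let $E_0\subset E$ be the subspace vanishing on the tall ends. It has bounded codimension.

Let $I'$ be the initial part of $I$ of length $\ell/\Lambda$. Up to the flow, it defines a chart with the same law as $I$. We mark its data with a prime, and keep the units of the first chart. Put
$$\mathsf D(v)=\sum_aw_av(a)^2,$$
and let $\mathsf D'$ be the same form in the second chart. Let $r$ be the largest dimension of a subspace of $E_0$ on which $\mathsf D'\ge\mathsf N/4$. Put $r=0$ if the first chart is atypical.

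**Proposition 6.2.** *We have*
$$\mathbb E[k-r]\le(1-n^{-O(\varepsilon)})\,\mathbb E\Delta+kn^{-\kappa/5},\tag{6.1}$$
$$\mathbb E\Delta'\le\mathbb E[k-r]+kn^{-\kappa/5}.\tag{6.2}$$

*Proof of Theorem 6.1.* Since $\mathbb E\Delta'=\mathbb E\Delta$, the proposition gives $\mathbb E[k-r]=o(k)$.

On $E$, use the squared norm $\mathsf N$ in typical charts and $\|\cdot\|_X^2$ in the others. By (3.1) and the equality of laws, the expected change of the logarithm of its determinant, from $(X,I)$ to $(g_{\log\Lambda}X,I')$, is $2\log\Lambda\sum_{i\le k}\lambda_i^+$.

The ratio of the two squared norms always lies between $n^{-C}$ and $n^C$. If both charts are typical, the second one is $\gtrsim\Lambda\mathsf N'\gtrsim\Lambda\mathsf D'$. So the ratio is $\gtrsim\Lambda$ on a subspace of dimension $r$. Hence
$$2\log\Lambda\sum_{i\le k}\lambda_i^+\ge k\big(\log\Lambda-(O(\varepsilon)+o(1))\log n\big),$$
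and we let $\varepsilon\to0$. ∎

### 6.2. Proof of (6.1)

Write $p=p_{E_0}$ and $f(a)=p(a,a)$. Then $f\lesssim1$ and $\int f\lesssim k$. For every $G\subset E_0$,
$$\int p_G(x,x')^2dx'\lesssim1,\qquad\iint p_G^2\lesssim k.\tag{6.3}$$

Let $\mathbb S'\subset\mathbb S$ be the part over $I'$. An end of the second chart is the base of a tower of $T$ over $\mathbb S'$, and the value of $v$ on it is the Birkhoff sum along that tower.

Let $\mathfrak B$ be the set excluded in Proposition 4.3. Add to it the points whose orbit $(T^jx)_{|j|\le R}$ avoids $\mathbb S'$ for $R/2$ consecutive steps. The same proof shows that $\mathfrak B$ still has expected measure $\lesssim\delta n$.

For $1\le s\le R$, let $\mathsf K_s(v,v')$ be the integral of $v(x)v'(T^sx)$ over the $s$-regular points $x$ with $Tx,\dots,T^sx\notin\mathbb S'$. By (6.3), removing a set of measure $u$ from such an integral changes the form by a squared Hilbert–Schmidt norm $\lesssim u$. Drop the towers of more than $R$ steps and expand the squares. We get
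$$\mathsf D'\ge\mathsf D+2\sum_{s\le R}\mathsf K_s+\mathsf{Err},\qquad\mathbb E_0\|\mathsf{Err}\|^2\lesssim R^2\delta n,\tag{6.4}$$
as quadratic forms on $E_0$. All norms of forms are Hilbert–Schmidt norms relative to $\mathsf N$. Note that $R^4\sqrt\delta\,n\ll k^2/n$.

**Lemma 6.3.** *Let $G\subset E_0$ be determined by the past. For $s<s_1$,*
$$\mathbb E_0\|\mathsf K_s\|^2_{G\times E_0}\lesssim\sqrt{k\,b(G)}+k^2/n,\qquad|\mathbb E_0\operatorname{tr}_G\mathsf K_s|\lesssim\delta n .$$
*Moreover, $\mathbb E_0\big\|\sum_{s_1\le s\le R}\mathsf K_s\big\|^2_{E_0\times E_0}\lesssim k^2/n$.*

*Proof.* The scalar product of $\mathsf K_s$ and $\mathsf K_{s'}$ on $G\times E_0$ is an integral of $p_G(a_0,a'_0)\,p(a_s,a'_{s'})$ over pairs of orbits. Let $s\ge s'$. There are three kinds of pairs.

Suppose first that $T^sx$ is farther than $M$ from all other landings. By (4.2), we may replace $p$ by $p^\sharp$, averaged in its first variable, with error $\lesssim\delta k$. We have $\int p^\sharp(y,x')^2dx'\lesssim1/m$ for every $y$. So these pairs contribute $\lesssim\sqrt{kn/m}+\delta k$.

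The remaining non-parallel pairs contribute $\lesssim\sqrt\delta\,k$, by Proposition 4.4, (6.3) and the Cauchy–Schwarz inequality.

For the remaining parallel pairs, the two first landings are within $M$. Each block is within $M$ of $\lesssim n^{0.002}$ blocks, and we avoid this loss as follows. If $s\ge2$, the first landings lie in one narrow end. If $s=1$, formula (4.2) remains valid when they are more than $n^{0.99+O(\varepsilon)}$ apart, since the itineraries are then admissible. In both cases we are left with $\lesssim1$ blocks for $\bar a'_0$, given the block of $\bar a_0$. These pairs contribute $\lesssim\sqrt{k\,b(G)}$. This proves the first estimate.

For $s\ge s_1$ we treat the parallel pairs differently. Those with $x$ or $x'$ in $\mathfrak B$ contribute $\lesssim\sqrt{\delta nk}$. For the others, use
$$2|p(a_0,a'_0)\,p(a_s,a'_s)|\le f(a_0)f(a_s)+f(a'_0)f(a'_s).$$
By Proposition 4.3, the partners of a given point have measure $\lesssim1/s$. The expected contribution is thus $\lesssim k^2/(ns)$, and we sum over $s$.

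Finally, the trace is an integral of $p_G(a_0,a_s)$ over single orbits. Apply (4.2), and use $|p_G|\lesssim1$ and $|p_G^\sharp|\lesssim m^{-1/2}$. ∎

Take a diffuse $G\subset E_0$ of codimension at most $\Delta$, and let $P$ be its orthogonal complement in $E_0$. By (T7) and concentration for independent variables,
$$\|\mathsf D-\mathsf N\|^2_{G\times E_0}\lesssim\sqrt{k\,b(G)}+n^{0.1},\qquad\operatorname{tr}_P\mathsf D=\dim P+O(n^{0.6}).$$
By time reversal, the forms $\mathsf K_s$ are symmetric, up to the errors already allowed in (6.4).

Put $\mathsf Q=\mathsf D+2\sum_{s<s_1}\mathsf K_s$. By Lemma 6.3, the right side of (6.4) equals $\mathsf N|_G\oplus\mathsf Q|_P$, up to an error of expected squared norm $\lesssim kn^{-\kappa/4}$.

The eigenvalues of $\mathsf Q|_P$ are $\lesssim1$, and its expected trace is $\dim P+O(kn^{-\kappa})$. So the expected number of its eigenvalues above $1/2$ is at least $n^{-O(\varepsilon)}\dim P-kn^{-\kappa}$. An error of squared norm $u$ has at most $16u$ eigenvalues below $-1/4$. This proves (6.1). ∎

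### 6.3. Proof of (6.2)

Assume that both charts are typical. Discard the following ends of the second chart:

- those that are tall in its own normalization;
- those with $A'\le n^{-2\kappa}$;
- those contained in $\mathfrak B$.

The expected number of discarded ends is $\lesssim n^{1-2\kappa}+\delta n\Lambda n^{2\kappa}\lesssim kn^{-\kappa}$.

Take a subspace of dimension $r$ on which $\mathsf D'\ge\mathsf N/4$. Let $G'$ be its subspace vanishing on the discarded ends. On $G'$ we have $\mathsf N'\gtrsim\mathsf N$. The Hilbert–Schmidt description of $b$ gives
$$b'(G')\lesssim\sum_{(\alpha,\beta)}\frac1{h'_\alpha h'_\beta}\Big(\sum_{i,j}p(a_i,b_j)\Big)^2.\tag{6.5}$$
Here $\alpha,\beta$ are retained ends in a common block of the second chart, and $(a_i),(b_j)$ are the itineraries of their towers. It is enough to show that the right side has expectation $\lesssim k^2/n$. Then $G'$ is diffuse outside probability $\lesssim n^{-\kappa/2}$.

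Let $s$ be the number of initial ends that the two itineraries share. We split the inner sum into three parts. For the first two we use $1/h'\le n^{2\kappa}w'$, which turns the outer sum into an integral.

*The terms other than $i=j\le s$.* Follow the two orbits backwards from $a_i$ and $b_j$. They are regular and not parallel, and their last landings, in $\alpha$ and $\beta$, are within $M$. By Proposition 4.4, these terms contribute $\lesssim n^{4\kappa}R^4\delta k$ in expectation.

*The term $i=j=s$.* The arc $\mathbb S'$ meets $\lesssim n/\Lambda$ ends of the first chart. For $s=0$, use (6.3). For $s>0$, the two points lie in one narrow end, and we use $|p|\lesssim1$ and (T1). Both contributions are $\lesssim n^{4\kappa}n/\Lambda$.

*The terms $i=j<s$.* By Proposition 4.3(3), their sum is $\lesssim sk/n+1$. The constant term, and the pairs with $s<s_1$, are bounded as in the preceding paragraph.

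Let $s\ge s_1$, and fix $\alpha$ and a dyadic range for $s$. By Proposition 4.3, we have $h'_\alpha,h'_\beta\gtrsim s$, and $\beta$ is within distance $\lesssim1/s$ of $\alpha$. By (T3) for the second chart, $\beta$ lies in a run of $\lesssim\Lambda/s$ ends. By (T1), the sum of $1/h'_\beta$ over these ends is $\lesssim1/s$. So the total is
$$\lesssim\frac{k^2}{n^2}\sum_\alpha\frac1{h'_\alpha}\sum_{\substack{s\text{ dyadic}\\ s\lesssim h'_\alpha}}s\ \lesssim\ \frac{k^2}n .$$
This proves (6.2). ∎

## Appendix A. Random graphs of triangles

We prove Proposition 3.1. We first study a model without tips and with any number of faces, and then compare it with (2.1).

A property holds *overwhelmingly* if, for each fixed $D$, it fails with probability $O(n^{-D})$. The constants $C$ in the property may depend on $D$.

### A.1. The model

A *configuration* is a matching of the half-edges of $V$ labelled trivalent vertices with cyclic orders, together with heights $h_e=e^{x_e}$ satisfying the triangle inequalities.

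Fix a large $K$, and cut the window $[-\log K,\log K]$ into equal *bins* of length $\rho\approx1/K$. A *type* is a triple of bins in which all triples of values satisfy the triangle inequalities. A vertex is *regular* if its values lie in a type.

We allow loops only at regular vertices. We require the interval spanned by the values in each component to meet the window. Give configurations the measure $e^{-|\mu(h)|}\prod dx_e$. Let $Z$ be its mass and $\mathbb U$ the corresponding probability.

Let $o_v$ be the oscillation of $x$ at the vertex $v$. A *system of exponents* is either $\alpha_v\equiv1/2$, or is obtained from this as follows. Put $\alpha_u=3/4$ at one vertex $u$, and $\alpha=1/4$ at the vertex, if any, that shares two edges with $u$.

Let $\Xi$ be the maximum of $\exp(0.8\sum_{v\in W}\alpha_vo_v)$ over all systems and all sets $W$ of at most $14$ vertices. Below, $C_0$ denotes constants independent of $K$.

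**Lemma A.1.** *Confine each $x_e$ of a graph with $s$ vertices to an interval of length at most one. Dangling half-edges are allowed. Let $c_v^2$ be the volume of the admissible triples at $v$. Then the admissible volume is at most $\prod c_v$. For each system of exponents, it is at most $C_0^s\exp(-\sum\alpha_vo_v)$.*

*Proof.* Each variable occurs at no more than two vertices, so the first bound is Finner's inequality [Fi]. The two long sides of a triangle differ by at most the short one. Hence $c_v\le C_0e^{-o_v/2}$.

Alternatively, fix the difference of the long sides at $u$ and regard them as one variable. Apply Finner's inequality to the other vertices, and then integrate the difference. This gives the exponent $1$ at $u$. It gives $0$ at a vertex sharing both long sides with $u$. Take the geometric mean of the two bounds. ∎

### A.2. The local limit

The *Bethe field* on the trivalent tree is the Markov field of heights in which the three lengths $y_i$ at each vertex are independent standard exponential variables.

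Put $\psi(x)=he^{-h/2}$, where $h=e^x$. On a subtree with $s$ vertices, the density of the field in the variables $x$ is $2^{-s}\prod\psi$ on admissible values. The product is over the dangling half-edges.

**Lemma A.2.** *Consider the frequencies of the patterns of bins seen within distance two of a vertex. The configurations in which they differ from those of the Bethe field by more than a given constant have exponentially small $\mathbb U$-measure, even when weighted by $\Xi^{1.2}$.*

*Proof.* Put $Z_0=2^V(3V/e)^{3V/2}$. Count the configurations whose vertices have the Bethe frequencies, for a very wide window with very fine bins. Stirling's formula gives $Z\ge e^{-o(n)}Z_0$.

For upper bounds, cut $\mathbb R$ into cells of length $\rho'$, and fix the proportions $\nu_i$ of half-edges in the cells. We have $(j-1)!!\le\sqrt2\,(j/e)^{j/2}$. By Lemma A.1, the mass of this histogram is at most
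$$2^{\#\{i:\nu_i>0\}}\,(3V/e)^{3V/2}\Big(\sum_{i,j,l}c_{ijl}\sqrt{\nu_i\nu_j\nu_l}\Big)^V.\tag{A.1}$$
The weight $\Xi^{1.2}$ affects boundedly many vertices, and leaves an exponent at least $0.01$ at each of them. So it changes the estimates below only by polynomial factors.

The sum in (A.1) stays bounded when $c_{ijl}$ is multiplied by $e^{0.005o}$. So we may assume that the range of $x$ has length $O(n)$.

If $cn$ cells are occupied, then a positive proportion of the vertices use a cell with $\nu_i=O(1/n)$. Each of these contributes $O(n^{-1/2})$, so this case is negligible. Only $e^{o(n)}$ histograms remain.

Let $\varphi=\sqrt{\nu/\rho'}$, a unit vector of $L^2(dx)$. As $\rho'\to0$, the sum in (A.1) is uniformly close to
$$\int_{\text{triangles}}\varphi(x_1)\varphi(x_2)\varphi(x_3)\,dx=2\operatorname{tr}\mathsf H^3 .$$
Here $\mathsf H$ is the Hankel operator on $L^2(0,\infty)$ with kernel $\varphi(\log(y+y'))/(y+y')$. Its Hilbert–Schmidt norm is one. Hence $\operatorname{tr}\mathsf H^3\le1$, and near equality forces the second singular value to be small.

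By the theorem of Adamjan, Arov and Kreĭn [AAK], that singular value is the operator distance from $\mathsf H$ to the Hankel operators of rank at most one. These have exponential kernels. So $\varphi$ is close in $L^2$ to a translate of $\psi$. The factor $e^{-|\mu|}$ forces this translate to be close to $\psi$.

For such histograms, the terms of the sum in (A.1) approximate the Bethe law of a vertex. Moreover, (A.1) counts all matchings within the cells equally. Concentration for independent vertices and for uniform matchings finishes the proof. ∎

### A.3. Pieces

An edge is *free* if both its vertices are regular. Cutting the free edges leaves *pieces*, whose dangling half-edges we call *legs*. A piece is *single* if it is one regular vertex, and *cyclic* if it contains a cycle.

Given the pieces, the legs in each bin are matched uniformly, and the heights of the free edges are exchangeable within each bin. This is a configuration model in the sense of Bollobás [Bo].

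By Lemma A.2, we may assume the following:

- the proportion of vertices outside single pieces is small when $K$ is large;
- each type occurs in at least $cn$ single pieces;
- each bin contains between one half and twice its Bethe number of half-edges.

**Lemma A.3.** *Let $K$ be large in terms of $\varepsilon$. Then $\mathbb E_{\mathbb U}\,\Xi^{1.2}\le n^C$, and the following hold overwhelmingly.*

1. *Pieces have at most $\log^2n$ vertices, $|x_e|\le C\log n$, and at most $\log^2n$ pieces are cyclic.*
2. *For $\eta<1/K$, there are $\lesssim n\eta^{2}+1$ pieces containing a height at most $\eta$.*
3. *At most $C$ pieces contain two exceptional edges.*
4. *Each piece, and the union of the cyclic pieces, contains at most $C$ heights outside $[n^{-\varepsilon},n^\varepsilon]$. Only cyclic pieces contain tall edges.*

*Moreover, with probability at least $n^{-C}$ there is no cyclic piece.*

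*Proof.* For a non-single piece with $s$ vertices and $r$ independent cycles, define the measure
$$C_0^s\,n^{1-r}\prod_{\text{legs}}\psi(x_e)\prod_edx_e .\tag{A.2}$$
Let $\mathcal I$ be its sum over the shapes of pieces. We claim that, for every function $\phi\ge0$ of these pieces, and on the event described above,
$$\mathbb E_{\mathbb U}\prod_{\text{pieces}}(1+\phi)\le n^C\exp\int\phi\,d\mathcal I .\tag{A.3}$$

Expand the product, and replace the vertices of the selected pieces by single pieces of arbitrary types. If a bin has $N_i$ legs, its matchings have weight comparable to $(N_i\rho/e)^{N_i/2}$. So each removed leg accounts for a factor at most $C_0\sqrt n\int_{\text{bin}}\psi$. Each new single piece, summed over its types, gives at least $n^{3/2}/C_0$.

The function $\mu$ changes by $O(1)$ per vertex. We restore the parities of the $N_i$ by giving boundedly many other single pieces types of the form $(i,i,i)$, at a cost $n^C$. A piece has $l=s+2-2r$ legs, and its labels can be chosen in at most $n^s$ ways. The resulting power is $n^{s+l/2-3s/2}=n^{1-r}$. This proves (A.3).

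Now apply Lemma A.1 to (A.2), on unit boxes. Each leg belongs to a regular vertex adjacent to an irregular one. If the values at the irregular vertex lie in a fixed interval, its factor $c_v$ tends to zero as $K\to\infty$. Otherwise, one of the two oscillations is large, or $\psi$ is small on the leg. So a small fraction of the exponents yields a factor $\tau^l$, where $\tau\to0$ as $K\to\infty$.

There are at most $C_0^ss^{2r}/r!$ shapes, and $s/n$ is small. Therefore, for large $K$, the pieces with at least $r$ cycles have $\mathcal I$-mass $O(n^{1-r})$, for each fixed $r$. This remains true with the weight $\exp(s+0.96\sum\alpha_vo_v)$. Together with (A.3), this gives (1) and the bound on $\Xi$. Replacing all the cyclic pieces as above gives the last assertion.

On trees, (A.2) is $n\,(2C_0)^s$ times the Bethe law. Under that law, a given height is at most $\eta$ with probability $O(\eta^2)$. Two given heights are at most $\eta$ with probability $O(\eta^3)$. Interpolating with the bound $\tau^l$, we get $\mathcal I$-masses $O(n\eta^{2-\varepsilon})$ and $O(n\eta^{3-\varepsilon})$. This gives (2), and (3) for trees.

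A set of $j$ edges in a piece with $r$ cycles has at least $(j-3r)/2$ boundary vertices, and at least one unless it is a whole component. So $j$ heights outside $[n^{-\varepsilon},n^\varepsilon]$ force
$$\sum o_v\ge c\max(1,j-6r)\log n .$$
This gives the bounds in (4) and completes (3). Finally, in a tree each height is at most the sum of the heights of the legs. ∎

### A.4. Comparison with charts

**The mass of (2.1), summed over labelled graphs, is at least $n^{-C}Z$.** Start from the pieces of a configuration without cyclic pieces, and remove a large fixed number of pairs of identical single pieces.

Match the legs one at a time. Never join two legs that are at distance at most two along a boundary component. This excludes at most four partners, and ensures that no face closes. With probability at least $n^{-C}$ we can continue until boundedly many legs remain. Match those arbitrarily. We obtain boundedly many faces, each containing a free edge.

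At polynomial cost, we can subdivide two free edges and join the new vertices by an edge of height about $n^{-C}$. Such an edge between two different faces merges them. Two interlaced such edges, along one side of a free edge, form a handle and do not change the number of faces.

Merge all the faces, and use handles to bring the number of vertices back to $V$. Euler's formula shows that the parity is right. Make one vertex in each of two handles a tip, and place a further handle on each side of $I$. The bands of these last handles have $\sigma=1$ and $\sigma=-1$, and we choose their heights much smaller than those of the original configuration. Then $\sum\sigma w$ has density at least $n^{-C}$ at zero. This proves the claim.

**Charts give configurations at polynomial cost.** Scale a chart so that its third smallest height lies in $[1,e]$. Add independent uniform variables in $[2n^{-2},2.1n^{-2}]$ to all heights. Let $e^*$ be the lowest band with $\sigma\ne0$, and add a uniform variable in $[0,1/n]$ to its area.

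Integrating $\boldsymbol\delta(\sum\sigma w)$ in this area gives a factor $h_{e^*}$. Bound $\ell^{-1}$ by $(w_1w_2)^{-1/2}$, using the two lowest bands other than $e^*$. These factors make $dh/h$ integrable for the two smallest heights.

Each tip has two sides of height at least $1/2$, and we integrate $\boldsymbol\delta(y)\boldsymbol\delta(y')$ in such heights. This fails only if the tips share both long sides and their third sides are the two lowest edges. In that case, the triangle inequality at the other vertex of the lowest edge supplies the missing integrable factor.

Thus the image of (2.1) has density at most
$$n^Ch_{e^*}(A_1A_2)^{-1/2}$$
with respect to $\prod e^{-A}dA\,dx$, apart from a polynomial number of choices of bands.

We claim that $h_{e^*}\le C\,\Xi$. At a zero, two of the three corners lie on the same side of $I$. So some adjacent band has $\sigma\ne0$, and two adjacent heights are at least $h_{e^*}/2$.

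Let $W$ consist of the tips, their neighbors, and the vertices of the three lowest edges. Take a level between a large constant and $h_{e^*}/4$. Only tips can have all three heights below it. Outside a set of levels of bounded logarithmic length, at least three vertices of $W$ have heights on both sides of the level.

The one exception occurs when both tips are below the level and share two edges. Their two other neighbors then have heights on both sides, and they do not share two edges, because $\Gamma$ is connected. Give one of them the exponent $3/4$. At every such level, the exponents of the vertices of $W$ that cross it now add up to at least $5/4$. This proves the claim.

Every connected configuration has $|\mu|\le1$ on an interval of scales of logarithmic length at least $c/n$. By Lemma A.3 and Hölder's inequality, properties that hold overwhelmingly under $\mathbb U$, with independent exponential areas, also hold overwhelmingly for perturbed charts.

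The perturbation changes two heights arbitrarily, and the others by a factor $1+O(n^{-2})$. It does not affect the estimates below, once runs are cut at those two bands. The integrable factors above also give a polynomial lower bound for these two heights.

The same computation without the widths shows that the pasts with polynomially bounded heights have $\boldsymbol\delta(y)\boldsymbol\delta(y')\prod dx$-mass at most $n^CZ$. So the normalizing constant of the conditional law of the widths is overwhelmingly at least $n^{-C}$. This gives (T7).

### A.5. Exploring the face

Fix the pieces, and reveal the matching while following runs along the faces. We take fewer than $n^{0.996}$ steps in total; longer runs are first subdivided. Each new pairing then reaches a given leg with probability at most $C/n$. Chernoff's bound gives the following.

> $(*)$ Among $j$ pairings, chosen as the exploration proceeds, overwhelmingly $\lesssim jj'/n+1$ land in sets of at most $j'$ pieces, chosen before each pairing.

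A *collision* is a pairing that lands in a piece already visited. A visited piece is *plain* if it is a tree that has been crossed exactly once.

A tree has at least three legs. So a walk that re-enters a plain piece through a matched leg leaves it through an unmatched one. Hence each collision, start or cyclic piece spoils only $O(1)$ plain pieces. Also, a second passage through a plain piece uses at most one edge of the first passage.

**(T1).** The count in runs follows from $(*)$ and Lemma A.3(2). Any $j$ prescribed pairings, with $j$ fixed, occur with probability at most $(C/n)^j$. So each fixed moment of the number of cycles of length at most $p$ is $n^{o(1)}$. The rays are long enough because $I$ is unlikely to pass within $n^{-C}$ of a zero. The other statements are in Lemma A.3.

**(T2).** Use Lemma A.3 with $\varepsilon=0.01$, so that the constants are absolute. Apart from boundedly many, the exceptional edges lie in distinct tree pieces. By the $\mathcal I$-mass computed in that lemma, there are at most $n^{0.07}$ of them.

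From each of $j$ given exceptional ends, walk for $n^{0.49}$ steps or until an exceptional piece is reached. To reach one, a pairing must land in it or in the first piece entered by one of the walks, or else a first pairing must land in a visited or cyclic piece.

Each such event has conditional probability at most $n^{-0.43}$, and serves at most three walks. As $0.43/3>0.07$, a union bound with $j$ large and fixed gives (T2).

**(T4).** Explore the shorter run $J$ first. All but $\lesssim1$ of its pieces are plain. So each visit of the second run to these pieces crosses $\lesssim1$ edges of $J$.

Such a visit begins either with a new pairing, or through a leg used for an earlier exit. The second case requires a collision or a cyclic piece at that exit, or a later pairing into the piece just beyond it. By $(*)$, the number $Y$ of visits satisfies
$$Y\lesssim kk'/n+Yk'/n+1 .$$
For $k'\le n^{0.995}$ this gives (T4), and the general case follows by subdivision.

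**(T6).** First explore the two runs containing $y+\theta$ and $y'+\theta$, together with their widths. Fix their relative position up to an error one; there are polynomially many choices. Each narrow end then has $\lesssim n^{0.001}$ *partners*, the other narrow ends that can occur with it for the same $\theta$.

Next explore two runs of $\lesssim M$ ends. By (T4), they cross $\lesssim mM/n$ of our edges. After each crossing, mark the pieces of the partners. The argument for (T4), applied to the marked pieces, shows that $\lesssim n^{0.001}m(M/n)^2$ pairs of partners are both crossed.

Each pair accounts for a set of $\theta$ of measure $\lesssim n^{0.001}$. The pairs of points within $4M$ in $I$ are covered by $\lesssim n/M$ pairs of such runs, by (T3), which is proved below. The total probability is $\lesssim n^{0.002}M/n=n^{-0.006}$.

**(T5).** We may assume that $|S|,|S'|\le n^{0.99}$. Explore $S$, which takes $\gtrsim|S|$ pairings. Adjacent bins form types, and each type has at least $cn$ unvisited single pieces. So, within a bounded number of pairings, the walk has probability at least $c$ to cross a single piece of a fixed type $(i,i,i)$.

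Such a crossing leaves the third leg of the piece unmatched. Few plain pieces are spoiled, so $\gtrsim|S|$ of these legs remain.

Now explore $S'$. If it crosses $\gtrsim|S'|$ free edges of $S$, we are done. Otherwise it makes $\gtrsim|S'|$ pairings, a positive proportion of them in bin $i$. Each pairing with one of the legs above leads it across a free edge of $S$. So it crosses $\gtrsim|S||S'|/n$ such edges, outside probability $\exp(-n^{0.7})$.

There are at most $\exp(n^{0.61})$ choices of $S,S'$, so a union bound applies. The statement on widths follows from (T7).

### A.6. The length of the exceptional ends

By (T1) and (T7), we have $A_a\lesssim1$, runs have width $\gtrsim k$, and the ordinary ends have total width $n^{1\pm O(\varepsilon)}$. It remains to control the exceptional ends. The argument does not use (T6).

Say that a point *returns* with parameters $(u,\eta)$ if a horizontal segment of length $u$ issued from it comes back within vertical distance $\eta$ of it. For a random point of a random surface, the probability of this depends only on $u\eta$. We claim that it is $\lesssim n^{-0.1}$ when $u\eta=n^{0.1}$.

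Choose an independent horizontal ray, and consider the charts given by its initial segments of integer length at most $n^C$. With probability $1-O(1/n)$, they all satisfy the estimates just recalled.

In the metric of $X$, the unit of height defined by $\mu=0$ is larger than one for the first chart, and smaller than one for the last. While it is at most one, shortening the segment by one changes $\lesssim1$ heights. So for one of these charts the unit is $1+o(1)$. We use that chart, with $u=n^{0.3}$ and $\eta=n^{-0.2}$.

Under $\mathbb U$, choose a band and a height in it uniformly, and follow the horizontal leaf across $n^{0.4}$ free edges. It meets a cyclic piece, or some piece twice, with probability $\lesssim n^{-0.2}$. Following several leaves gives the corresponding moment bounds. So, overwhelmingly, the proportion of such leaves is $\lesssim n^{-0.2}$. By §A.4, the same is true in our charts. Since $A_a\lesssim1$, it is also true for the area measure.

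A random horizontal segment of length $u$ crosses more than $n^{0.4}$ free edges with probability $O(n^{-0.1})$. A random point is within vertical distance $\eta$ of the segment defining the chart with probability $\lesssim\eta$. Any other returning point visits its initial band twice. The claim follows.

Now take a random chart with $\ell=n$, measured on $X$. A uniform point of $I$ is a uniform point of $X$. If it lies in an end with $h\le n^{-0.9}$, it returns with parameters $(n,n^{-0.9})$. So, outside probability $n^{-0.04}$, these ends have total width at most $n^{0.95}$.

Let $t$ be the unit of height in this chart. By (T1), the other ends have total width $\lesssim n/t+n^{0.9}$, while $\ell\gtrsim n/t$. Hence $t=n^{O(\varepsilon)}$, and the total width $\ell_1$ of the exceptional ends is $\lesssim n^{0.95}$.

Outside a set of pasts of probability $n^{-0.02}$, this bound holds with conditional probability at least $1/2$. For such a past, log-concavity and (2.1) give
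$$\tfrac12\ \lesssim\ \frac{n^{0.95}}{\mathbb E_0\ell_1}\cdot\frac{n+\mathbb E_0\ell_1}n .$$
So $\mathbb E_0\ell_1\lesssim n^{0.95}$. The exponential tail of $\ell_1$ gives (T3), and Proposition 3.1 is proved. ∎
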